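\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\nf}{nf}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\D}{D}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
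\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eps}{\varepsilon}

\title[Sharp CM minimization without equivariance]{Sharp CM minimization for extremal manifolds without equivariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a CM minimization theorem for arbitrary degenerations to an extremal K\"ahler manifold, assuming no group action on the family.
The minimizers of the relative CM degree are exactly the twists of the extremal filling by automorphisms of its special fiber.
The excess degree of any other filling controls its $L^{n/(n-1)}$-distance to the minimizers, with a constant depending only on the special fiber, and the exponent is optimal.
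This removes the equivariance and maximality hypotheses from a theorem of Frey and makes it quantitative.
The estimate extends to klt special fibers, for which it is equivalent to uniform relative K-stability.
\end{abstract}

\maketitle

\section{Introduction}

A family of polarized varieties over a punctured disc can be filled in many ways, and a moduli theory has to say which fillings are preferred and how they are related.
The \emph{CM minimization conjecture} \cite{Wan12,WX14} proposes a numerical answer: fillings with K-polystable special fiber should minimize the degree of the Chow--Mumford (CM) line bundle.
Separatedness of moduli is then a matter of understanding the case of equality.

For Fano varieties these questions are settled \cite{BX19,ABHLX20,Fre26b}.
For general polarizations, Hattori \cite{Hat24} proved strict minimization when the special fiber is smooth, has discrete automorphism group and carries a constant scalar curvature K\"ahler (cscK) metric.
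Frey allowed automorphisms and extremal metrics, provided that the symmetry extends to both fillings:

\begin{theorem}[{\cite[Theorem 1.2]{Fre25}}]\label{thm:frey}
Let $(\X,\cL)$ and $(\X',\cL')$ be models of $(X,L)$, both equivariant for a maximal torus $T$ of $\Aut(X,L)$.
Suppose that $(\X_0,\cL_0)$ is smooth and extremal, and that $T$ specializes to a maximal torus of $\Aut(\X_0,\cL_0)$.
Then $\CM(\X_\xi,\cL_\xi)\le\CM(\X',\cL')$ for an explicit rational one-parameter subgroup $\xi$ of $T$.
Equality holds exactly when $(\X',\cL')$ is a twist of $(\X,\cL)$ by a one-parameter subgroup of $T$.
\end{theorem}

These hypotheses prevent the rank of the automorphism group from jumping.
They also exclude the degeneration of $\PP^1\times\PP^1$ to the Hirzebruch surface $\mathbb F_2$, whose extremal vector field does not deform.
Without a torus action, Frey \cite{Fre26a} later bounded the Calabi functional below in terms of CM degrees, which gives the non-strict inequality for cscK special fibers.
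For trivial families more is known: see \cite{DR24} for arcs, and \cite{BJ25} for an $L^1$-estimate for test configurations that are equivariant for a given group of isometries of the extremal metric.
Here we treat all families and all competing models, determine the case of equality, and prove an optimal estimate.

\subsection{Main results}

Let $R=\C[\![t]\!]$ and $K=\C(\!(t)\!)$. Any other discrete valuation ring with residue field $\C$ reduces to this one by completion.
Let $(Y,H)$ be a normal polarized complex variety of dimension $n\ge2$, and put
\[
p=\frac n{n-1}.
\]
Let $(\X,\cL)$ be a model over $R$ with special fiber $(Y,H)$, and let $(\X',\cL')$ be any model of the same generic fiber. We often omit polarizations from the notation.

The pair determines a filtration $\F$ of the section ring of $(Y,H)$, as in \cite{BX19,Hat24}.
Let $\chi$ be the extremal vector field of $(Y,H)$.
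The inner product $\langle\F,\chi\rangle$ makes sense even when $\F$ is not invariant (Section~\ref{sec:torus}), and we define the \emph{relative CM degree}
\[
\CM_\chi(\X',\X)=\CM(\X')-\CM(\X)+\langle\F,\chi\rangle .
\]
We write $d_r$ for the $L^r$-distance between models (Section~\ref{sec:norms}).

\begin{definition}\label{def:twist}
Let $\beta$ be a rational one-parameter subgroup of $\Aut(Y,H)$.
A \emph{twist of $\X$ by $\beta$} is a model $\X''$ over some $R[t^{1/d}]$, with reduced special fiber, whose filtration relative to $\X$ is the weight filtration of $\beta$.
\end{definition}

If $\beta$ extends to $\X$, the twisted model $\X_\beta$ of \cite{Fre25} is an example, but $\beta$ need not extend.
For instance, if $\X$ is a test configuration for $Y'$ with central fiber $Y$, then $Y'\times\Spec R$ is a twist of $\X$.

\begin{theorem}\label{thm:main}
Suppose that $(Y,H)$ is smooth and admits an extremal metric. There is $\delta>0$, depending only on $(Y,H)$, with the following property.
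For every model $\X$ with special fiber $(Y,H)$ and every model $\X'$ of the same generic fiber, there is a twist $\X''$ of $\X$ such that
\begin{equation}\label{eq:main}
\CM_\chi(\X',\X)\ \ge\ \delta\, d_p(\X',\X'').
\end{equation}
Moreover, $\CM_\chi(\X',\X)=0$ if and only if $\X'$ is a twist of $\X$.
\end{theorem}

For cscK metrics $\chi=0$, and we obtain a description of all minimizers.

\begin{corollary}\label{cor:csck}
If the special fiber $(Y,H)$ of $\X$ is smooth and cscK, then every model $\X'$ satisfies
$\CM(\X')\ge\CM(\X)+\delta\,d_p(\X',\X'')$ for some twist $\X''$ of $\X$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\CM(\X')=\CM(\X)$;
\item $\X'$ is a twist of $\X$;
\item $(\X'_0,\cL'_0)$ has a test configuration with central fiber $(Y,H)$;
\item $K_{\X'}$ is $\Q$-Cartier and $(\X_0',\cL'_0)$ is klt and K-semistable.
\end{enumerate}
In particular, every minimizer has smooth special fiber.
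\end{corollary}

In the equivariant case we recover Theorem~\ref{thm:frey} with a remainder term.

\begin{corollary}\label{cor:equiv}
Under the hypotheses of Theorem~\ref{thm:frey}, and with the same $\xi$, there is a rational one-parameter subgroup $\zeta$ of $T$ such that
$\CM(\X')\ge\CM(\X_\xi)+\delta\,d_p(\X',\X_\zeta)$.
\end{corollary}

The proof is algebraic and applies to singular fibers. It also shows that neither the stability hypothesis nor the exponent in \eqref{eq:main} can be improved.

\begin{theorem}\label{thm:klt}
Let $(Y,H)$ be klt, and consider models $\X$ with special fiber $(Y,H)$ for which $K_\X$ is $\Q$-Cartier.
\begin{enumerate}[(i)]
\item If $(Y,H)$ is uniformly relatively K-stable, then the conclusions of Theorem~\ref{thm:main} hold.
\item If the estimate \eqref{eq:main} holds for the trivial model $\X=Y\times\Spec R$, with some $\delta>0$ and all $\X'$, then $(Y,H)$ is uniformly relatively K-stable.
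\item If $r>p$, then for every $\X$ and every $\delta>0$ the estimate fails with $d_r$ in place of $d_p$.
\end{enumerate}
\end{theorem}

Stability here refers to ordinary test configurations (Definition~\ref{def:stable}).
A polarized manifold is extremal if and only if it is uniformly relatively K-stable; see \cite{AJL23,BJ25} for necessity and \cite[Theorem C]{Tru26} for the equivalence.
Thus Theorem~\ref{thm:main} follows from part (i), and its conclusion characterizes extremal manifolds.
We do not address strict minimization for fibers that are K-polystable but not uniformly so.

\subsection{Strategy of the proof}

The first step is to extend $\F$ to the spaces $H^0(Y,kH+mK_Y)$.
Up to a term that vanishes when $\X'_0$ is reduced, the difference of CM degrees is the derivative of the mean weight in the direction of $K_Y$.
An extension theorem, proved with the iteration of Berndtsson--P\u aun \cite{BP10}, bounds the extended filtration from below.
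This bound survives the passage to a torus-invariant initial filtration, an operation used in K-stability by Codogni--Stoppa \cite{CS16}.
Stability then forces the initial filtration to be close to the weight filtration of some $\xi$.
A priori this holds only asymptotically, but the extension theorem yields it in fixed degrees.

The second step turns $\xi$ into a model.
A twist in a given direction exists once finitely many linear inequalities hold, and these are read off from the equations of $\X$.
The first step shows that $\xi$ almost satisfies them, and Hoffman's error bound \cite{Hof52} gives an exact solution nearby.
This proves \eqref{eq:main} for $d_1$. A Sobolev inequality on the special fiber of the twist improves $d_1$ to $d_p$.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes notation for norms, models and filtrations.
Section~\ref{sec:adjoint} carries out the first step.
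Section~\ref{sec:main} constructs the twist and proves the results above.

\section{Preliminaries}\label{sec:prelim}

We write $V=H^n$ and $\bar S=-nV^{-1}K_Y\cdot H^{n-1}$.

\subsection{Norms and models}\label{sec:norms}

We refer to \cite{BE21} for norms, which we write additively.
A \emph{norm} on a finite-dimensional $K$-vector space is a function $\nu$, infinite exactly at $0$, with $\nu(cs)=\ord_t c+\nu(s)$ and $\nu(s+s')\ge\min\{\nu(s),\nu(s')\}$.
Over the trivially valued field $\C$, a norm is the same as a decreasing \emph{filtration}, and we use that word.
Values are rational, except for twists by real one-parameter subgroups.

Two norms have a common orthogonal basis $(e_i)$, and the numbers $\nu'(e_i)-\nu(e_i)$ form their \emph{relative spectrum}.
The number of these that are at least $c$ is the largest dimension of a subspace on which $\nu'\ge\nu+c$.
Their sum $\vol(\nu',\nu)$ satisfies the cocycle rule, and
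\begin{equation}\label{eq:det}
\nu'\ge\nu\quad\Longrightarrow\quad \nu'\le\nu+\vol(\nu',\nu).
\end{equation}

Norms on a section ring are always graded, satisfy $\nu(ss')\ge\nu(s)+\nu(s')$, and differ from each other by $O(k)$ in degree $k$.
The relative spectrum in degree $k$, divided by $k$, equidistributes to a compactly supported probability measure $\mu$ \cite{CM15,BE21}.
The formula $d_r(\nu,\nu')=(\int|\lambda|^rd\mu)^{1/r}$ defines a pseudometric for $r\ge1$.
Comparing a filtration $\F$ with the trivial one gives a measure $\mu_\F$, its mean $E(\F)$, the norms $\|\F\|_r$, and the total weight $w_\F(k)$.

A \emph{model} of a polarized $K$-variety $(X,L)$ is a normal flat projective $R$-scheme $\X'$ with an ample $\Q$-line bundle $\cL'$ and an identification of its generic fiber with $(X,L)$.
It defines the norm $\nu'(s)=\min_E\ord_E(s)/\ord_E(t)$ on $H^0(X,kL)$. Here $E$ runs over the components of $\X'_0$, and $s$ is viewed as a rational section of $k\cL'$.
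Distances between models are distances between their norms.

For divisible $k$, let $w(k)$ be the length of the lattice $H^0(\X',k\cL')$ relative to $H^0(\X,k\cL)$.
The difference of CM degrees is defined by
\begin{equation}\label{eq:CM}
\frac{w(k)}{k\,h^0(X,kL)}=\text{const}-\frac{\CM(\X')-\CM(\X)}{2k}+O(k^{-2}).
\end{equation}
This is twice the quantity in \cite{Fre25}, and matches the normalization of \cite{BHJ17}.

Over $R[t^{1/d}]$ we keep $\ord_t t=1$ and divide lengths by $d$. Models over different rings are compared after normalized base change.
The norm of a normalized base change is Galois invariant, so it is the scalar extension of the original norm.
Hence distances are unchanged. The CM degree does not increase, because normalization enlarges the lattices without changing the leading term of $w(k)$.

Suppose that $\X$ has special fiber $(Y,H)$. Its norm $\nu$ is then multiplicative.
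The \emph{reduction} of a norm $\nu'$ is the filtration
\[
\F(\bar s)=\max\{\nu'(s) : s\in H^0(\X,k\cL),\ s|_Y=\bar s\}.
\]
An $R$-basis $(e_i)$ orthogonal for $\nu'$ reduces to an orthogonal basis for $\F$, with $\F(\bar e_i)=\nu'(e_i)$.
Thus $w_\F=\vol(\nu',\nu)$ and $\|\F\|_r=d_r(\nu,\nu')$.
Reduction preserves order and volumes, so comparison with the minimum of two norms shows that it does not increase $d_1$.
The filtration of $\X'$ relative to $\X$, used in the introduction, is the reduction of the norm of $\X'$, considered in divisible degrees.

\begin{lemma}\label{lem:sup}
If $\nu$ is multiplicative, then $\nu'\le\nu+c_nk\,d_1(\nu,\nu')$ in degree $k$, where $c_n=2+2^{n+2}$.
If in addition both norms come from models and $d_1(\nu,\nu')=0$, then $\nu'=\nu$.
\end{lemma}

\begin{proof}
Let $d>d_1(\nu,\nu')$, and let $s$ have degree $k$ with $\nu'(s)-\nu(s)=ck$.
For large $j$, we have $\nu'\ge\nu-2djk$ on a subspace of at least half the dimension in degree $jk$.
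Multiplying by $s^j$ gives a subspace in degree $2jk$, of asymptotic proportion at least $2^{-n-1}$, on which $\nu'\ge\nu+(c-2d)jk$.
Hence $2^{-n-2}(c-2d)\le d$.

In the second case $\nu'\le\nu$, so $G=\cL-\cL'$ is an effective vertical divisor on a common birational model. We have
$0=(n+1)Vd_1(\nu,\nu')=\sum_jG\cdot\cL^j\cdot\cL'^{\,n-j}\ge G\cdot\cL'^{\,n}$.
So $G$ contains no component of $\X_0'$, which gives $\nu'\ge\nu$.
\end{proof}

\subsection{Test configurations}

We recall some facts from \cite{BHJ17,BJ21}. Assume from now on that $Y$ is klt.
Let $Y^{\rm div}$ be the set of valuations $c\ord_E$ with $c\in\Q_{\ge0}$, and let $A\ge0$ be the log discrepancy on it.
For an ample $\Q$-line bundle $P$, normal ample test configurations of $(Y,P)$ correspond to \emph{Fubini--Study functions}
\[
\psi(v)=k^{-1}\max_i\{\lambda_i-v(\sigma_i)\},\qquad v\in Y^{\rm div},
\]
where $\lambda_i\in\Q$ and the sections $\sigma_i\in H^0(Y,kP)$ have no common zero.
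Write $[P,\psi]$ for the polarization of the compactified test configuration $\Y\to\PP^1$. Intersection numbers are taken on a common birational model.
The filtration of $\psi$ is $\F_\psi(s)=\inf_v\{v(s)+k\psi(v)\}$ in degree $k$. We write $\mu_\psi$, $E(\psi)$ and $\|\psi\|_r$ for its invariants.

\begin{enumerate}[(T1)]
\item We have $(n+1)P^nE(\psi)=[P,\psi]^{n+1}$ and $\max\operatorname{supp}\mu_\psi=\sup\psi$. Mixed intersection numbers increase with each function. If $\psi\ge0$, then $[P,\psi]$ is nef and $E(\psi)\ge\sup\psi/(n+1)$.
\item For $P=H$ there is a finitely supported probability measure $\MA(\psi)$ such that, for every Fubini--Study function $\theta$,
\[
V^{-1}([H,\theta]-[H,\psi])\cdot[H,\psi]^n=\int(\theta-\psi)\MA(\psi)\ge E(\theta)-E(\psi).
\]
\item With $K^{\log}_\Y=K_{\Y/\PP^1}+\Y_{0,\red}-\Y_0$, the Mabuchi functional is
\begin{align*}
M(\psi)&=V^{-1}K_\Y^{\log}\cdot[H,\psi]^n+\bar SE(\psi)\\
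&=\int A\MA(\psi)+V^{-1}K_Y\cdot[H,\psi]^n+\bar SE(\psi).
\end{align*}
It is unchanged by adding constants to $\psi$, is homogeneous under base change, and equals the Donaldson--Futaki invariant if $\Y_0$ is reduced.
\item For a filtration $\F$, put $\psi_k(v)=k^{-1}\max_\sigma\{\F(\sigma)-v(\sigma)\}$, over nonzero $\sigma$ of degree $k$. As $k\to\infty$ by divisibility, $\psi_k$ increases and $d_1(\F_{\psi_k},\F)\to0$.
\end{enumerate}

\subsection{Invariant, twisted and initial filtrations}\label{sec:torus}

The group $\Aut(Y,H)$ includes the scalars on $H$. Fix a maximal torus $T$ in it, with cocharacter lattice $N$.
For a rational or real one-parameter subgroup $\beta$ of $\Aut(Y,H)$, let $\W_\beta(s)$ be the least $\beta$-weight occurring in $s$.
This \emph{weight filtration} is multiplicative. We denote its Donaldson--Futaki invariant by $\Fut(\beta)$.
By \eqref{eq:CM}, a twist $\X''$ of $\X$ by $\beta$ satisfies
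\begin{equation}\label{eq:twistCM}
\CM(\X'')-\CM(\X)=\Fut(\beta).
\end{equation}

For any filtration $\F$ and $\xi\in N_\R$, set
\[
\langle\F,\xi\rangle=\lim_{k\to\infty}\frac1{k^2h^0(Y,kH)}\sum_i\F(s_i)\W_\xi(s_i),
\]
where $(s_i)$ is a common orthogonal basis in degree $k$.
The limit exists and equals $\frac12(\|\F\|_2^2+\|\W_\xi\|_2^2-d_2(\F,\W_\xi)^2)$.
On weight filtrations this defines an inner product on $N_\R$, with norm $|\cdot|$.
The \emph{extremal vector field} $\chi\in N_\Q$ is defined by
\[
\Fut(\xi)+\langle\W_\xi,\chi\rangle=0\qquad\text{for all }\xi\in N_\R .
\]

If $\G$ is $T$-invariant, its twist $\G_\xi$ is the invariant filtration with $\G_\xi(s)=\G(s)+\omega(\xi)$ for $s$ of weight $\omega$. Then $\|\G_{-\xi}\|_1=d_1(\G,\W_\xi)$. On invariant filtrations, $\langle\,\cdot\,,\chi\rangle$ is $d_1$-Lipschitz.

\begin{definition}\label{def:stable}
The variety $(Y,H)$ is \emph{uniformly relatively K-stable} if there is $\delta_0>0$ such that every $T$-invariant Fubini--Study function satisfies
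\[
M(\psi)+\langle\F_\psi,\chi\rangle\ge\delta_0\min_{\xi\in N_\R}d_1(\F_\psi,\W_\xi).
\]
\end{definition}

The right-hand side is comparable to the reduced $J$-functional by \cite[Theorem 7.9]{BHJ17}.

Choose $\beta_1,\dots,\beta_e\in N$ forming a basis of $N_\Q$, with $\beta_1$ a positive multiple of $\chi$ if $\chi\neq0$. Order the characters of $T$ lexicographically by their values on the $\beta_j$.
Let $\ini s$ be the component of $s$ of least weight.
The \emph{initial filtration} $\ini\F$ is defined by letting $\{\ini\F\ge\lambda\}$ be the span of the $\ini s$ with $\F(s)\ge\lambda$.
It is $T$-invariant, and equals $\ini_{\beta_e}\cdots\ini_{\beta_1}\F$, where $\ini_\beta$ is the same operation for a single one-parameter subgroup.

If $(s_i)$ is a basis compatible with $\F$ and with the flag defined by the ordered weights, then $(\ini s_i)$ is an orthogonal basis for $\ini\F$ with the same values.
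That flag refines $\W_\chi$, so
\begin{equation}\label{eq:initial}
w_{\ini\F}=w_\F,\qquad \langle\ini\F,\chi\rangle=\langle\F,\chi\rangle .
\end{equation}

\section{Relative stability for adjoint filtrations}\label{sec:adjoint}

Let $\X$ be a model with klt special fiber $(Y,H)$ and with $K_\X$ $\Q$-Cartier, and let $\X'$ be any other model of its generic fiber $(X,L)$.
The aim of this section is Theorem~\ref{thm:stability}. No stability is assumed until Section~\ref{sec:stab}.
The letter $C$ denotes positive constants depending only on $(Y,H)$.

We use two results on excellent $\Q$-schemes. The first is the existence of log resolutions \cite{Tem18}. The second is Kawamata--Viehweg vanishing \cite{Mur25} in the following form.
Let $Z$ be regular and projective over a regular affine base, which it dominates. Let $\cM\sim_\Q K_Z+\Delta+\cN$ be a line bundle, with $\Delta$ snc, $\lfloor\Delta\rfloor=0$, and $\cN$ relatively semiample and big. Then $H^1(Z,\cM)=0$.
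With these, the usual proof of inversion of adjunction \cite[Theorem 5.50]{KM98} shows that $(\X,Y)$ is plt. In particular, $X$ is klt.

\subsection{The CM degree as a slope}

Fix $m_0\ge1$ with $m_0K_Y$ Cartier.
Roots of line bundles lift from $Y$ to $\X$, by proper base change for roots of unity. We may therefore regard $\cL$ and $m_0K_\X$ as line bundles extending $H$ and $m_0K_Y$.
For a degree $q=(k,m)\in\Z\times m_0\Z$ with $|m|\le2m_0k$, put
\[
\cL_q=k\cL+mK_\X,\qquad H_q=\cL_q|_Y,\qquad\Lambda_q=H^0(\X,\cL_q),\qquad S_q=H^0(Y,H_q).
\]
These form bigraded rings $\Lambda$ and $S$, and we write $\Lambda_K=\Lambda\otimes_RK$.

Replacing $H$ by a fixed multiple affects only the constants in our results.
By Fujita vanishing on $Y$ and $Y\times Y$, we may thus assume that each $H_q$ with $q\ne0$ is very ample with no higher cohomology, and that all multiplication maps of $S$ are surjective.
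Then $\Lambda/t\Lambda=S$, and $H\pm K_Y$ is ample.

For a filtration $\G$ of $S$, the invariants $E$, $d_r$ and $\langle\,\cdot\,,\chi\rangle$ refer to the degrees $(k,0)$. For rational $q$, put
\[
I(q)=\lim_{j\to\infty} n!\,j^{-n-1}w_\G(jq),
\]
so that $I(1,0)=VE(\G)$.
If $\eps\mapsto I(1,\eps)$ has a two-sided derivative $\dot I$ at $0$, we say that $\G$ has \emph{slope}
\[
\D(\G)=V^{-1}\dot I+\bar SE(\G).
\]
For a product test configuration $(\Y,\cH)$ we have $(n+1)I(1,\eps)=(\cH+\eps K_{\Y/\PP^1})^{n+1}$. Since weights add under twisting, (T3) gives
\begin{equation}\label{eq:Dtwist}
\D(\G_\xi)=\D(\G)+\Fut(\xi).
\end{equation}

A \emph{vertical valuation} is $u_E=b_E^{-1}\ord_E$, where $E$ is a prime divisor over $\X$ with $b_E=\ord_Et>0$. Put $A(u_E)=b_E^{-1}A_\X(E)-1\ge0$.
Sections are evaluated using local generators of $\cL_q$.
Let $\cZ$ be a common resolution of $\X$ and $\X'$, and write $\cL'=\cL+G$ on $\cZ$ with $G$ vertical.
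Extend the norm of $\X'$ to $\Lambda_K$ by
\begin{equation}\label{eq:nu}
\nu'(s)=\min_{E\subset\cZ_0}\{u_E(s)+ku_E(G)+mA(u_E)\},\qquad s\in\Lambda_{(k,m),K}.
\end{equation}
From now on $\F$ denotes its reduction, a filtration of $S$.

\begin{proposition}\label{prop:slope}
The filtration $\F$ has slope
\[
\D(\F)=\CM(\X')-\CM(\X)-V^{-1}(\X'_0-\X'_{0,\red})\cdot\cL'^{\,n}.
\]
\end{proposition}

\begin{proof}
Adding a multiple of $\cZ_0$, we may assume $G\ge0$.
Put $\cK=K_\X+\sum_Eb_EA(u_E)E$ on $\cZ$.
To intersect $n+1$ classes, each written as a pullback from $\X$ plus a vertical divisor, we expand and discard the term with no vertical factor.

We first derive the Wang--Odaka formula \cite{Wan12,Oda13} in this setting.
Since $X$ has rational singularities and the models are normal, the higher cohomology of $k\cL$ and $k\cL'$ on $\cZ$ has length $O(k^{n-1})$.
After rescaling so that $G$ is Cartier, this gives $w(k)=\sum_{j=1}^k\chi(G,k\cL+jG)+O(k^{n-1})$, where $\chi(G,\cdot)$ is the Euler characteristic. By Riemann--Roch on $G$,
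\[
w(k)=\frac{\cL'^{\,n+1}}{(n+1)!}k^{n+1}-\frac{K_\cZ\cdot(\cL'^{\,n}-\cL^n)}{2\,n!}k^n+O(k^{n-1}).
\]
The divisor $K_\cZ$ differs from $\cK+\cZ_0-\cZ_{0,\red}$ by horizontal exceptional divisors. These contribute nothing, as they are contracted on the graph of $\X'\dashrightarrow\X$. Hence
\begin{equation}\label{eq:WO}
V\big(\CM(\X')-\CM(\X)\big)=\cK\cdot\cL'^{\,n}+\tfrac{\bar S}{n+1}\cL'^{\,n+1}+(\X'_0-\X'_{0,\red})\cdot\cL'^{\,n}.
\end{equation}

It remains to show that $(n+1)I(1,\eps)=(\cL'+\eps\cK)^{n+1}+O(\eps^2)$.
Up to $O(j^n)$, the weight $w_\F(j,j\eps)$ is the length of $H^0(\cZ,j(\cL'+\eps\cK))$ relative to $\Lambda_{(j,j\eps)}$.
The classes
\[
\cN^\pm=(1-|\eps|)\cL'+(|\eps|\cL+\eps K_\X)\pm c|\eps|\cZ_0
\]
are semiample, so the corresponding lengths have leading terms $(j\cN^\pm)^{n+1}/(n+1)!$.
For a fixed large $c$, we pass from $j\cN^-$ to $j(\cL'+\eps\cK)$, and then to $j\cN^+$, by adding $O(j|\eps|)$ components $E$ of $\cZ_0$ one at a time.
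At each step the line bundle on $E$ embeds in $j(\cL'+|\eps|\mathcal B)|_E$ for a fixed ample $\mathcal B$. So the length grows by at most $(\cL'^{\,n}\cdot E+O(\eps))j^n/n!+o(j^n)$.
The first passage gives the required upper bound for $I(1,\eps)$, and the second gives the lower bound.
\end{proof}

\subsection{An extension theorem}

For a norm $\nu'$ on $\Lambda_K$ and a degree $q'=(k',m')\neq0$, put
$\varphi_{q'}(u)=k'^{-1}\max_\sigma\{\nu'(\sigma)-u(\sigma)\}$, over nonzero $\sigma$ of degree $q'$.
The maximum is attained on any orthogonal basis.

\begin{definition}
The norm $\nu'$ is \emph{adjoint} if, whenever $q=(k,m)$ and $q'=(k',m')$ satisfy $l:=m-km'/k'\ge1$, every $s$ of degree $q$ satisfies
\begin{equation}\label{eq:adjoint}
\nu'(s)\ \ge\ \kappa(s):=\inf_u\{u(s)+k\varphi_{q'}(u)+lA(u)\}.
\end{equation}
Here $u$ runs over the vertical valuations.
A filtration $\G$ of $S$ is \emph{adjoint} if its scalar extension $\G_K$ is adjoint for the trivial model $Y_R$.
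\end{definition}

The norm \eqref{eq:nu} is adjoint, because $\varphi_{q'}(u_E)\le u_E(G)+\frac{m'}{k'}A(u_E)$ for $E\subset\cZ_0$.

The quantity $u(s^{k'}/\sigma^k)+k'lA(u)$ is the order along $u$ of the rational pluricanonical form $s^{k'}/\sigma^k$, viewed as a logarithmic form. It does not depend on $\X$.
Therefore automorphisms of $(X,L)$ preserve adjointness.

For a filtration $\G$, let $\psi_{q'}$ be the Fubini--Study function of $H_{q'}/k'$ defined by $\G$ on $S_{q'}$, as in (T4).
Take a $\C^*$-equivariant log resolution of $Y\times\A^1$ dominating its test configuration, and let $E$ run over the components of the central fiber.
As $Y$ is klt, $A(u)\ge u(\sum b_EA(u_E)E)$ for every vertical $u$.
So the infimum in \eqref{eq:adjoint}, whether taken over $Y_R$ or over $Y\times\A^1$, is attained at one of the $u_E$.
These satisfy $u_E(\sum t^js_j)=\min_j\{j+v_E(s_j)\}$ and $A(u_E)=A(v_E)$ with $v_E\in Y^{\rm div}$, and every element of $Y^{\rm div}$ extends to a vertical valuation in this way \cite[\S4]{BHJ17}.
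Thus $\G$ is adjoint if and only if
\begin{equation}\label{eq:adjointF}
\G(s)\ge\inf_{v\in Y^{\rm div}}\{v(s)+k\psi_{q'}(v)+lA(v)\}\qquad(s\in S_q,\ l\ge1).
\end{equation}
In particular, positive rational multiples of adjoint filtrations are adjoint.

\begin{theorem}\label{thm:extension}
The reduction of an adjoint norm is adjoint.
\end{theorem}

We work over the surface $xy=t$, as is done for Fano varieties in \cite{ABHLX20}.

\begin{proof}
Fix $q,q'$ with $l\ge1$. Choose an $R$-basis $(\sigma_i)$ of $\Lambda_{q'}$ orthogonal for $\nu'$, and put $\lambda_i=\nu'(\sigma_i)$.
This basis computes $\varphi_{q'}$, and its reduction computes $\psi_{q'}$.
Let $0\ne\bar s\in S_q$, and let $c\in\Q$ be smaller than the right-hand side of \eqref{eq:adjointF} for $\bar s$.
We claim that for every lift $s\in\Lambda_q$ of $\bar s$ there is a lift $s_0$ with
\begin{equation}\label{eq:iterate}
\kappa(s_0)\ge(1-1/l)\,\kappa(s)+c/l .
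\end{equation}
Since $A\ge0$, we have $\kappa(s)>-\infty$. Iterating \eqref{eq:iterate} and using $\nu'\ge\kappa$ shows that the reduction of $\nu'$ is at least $c$ on $\bar s$, as required.

Let $B=\Spec R[x,y]/(xy-t)$ and $\X_B=\X\times_RB$. The divisor $D=\{y=0\}$ in $\X_B$ is $Y\times\A^1_x$.
Choose $d\ge1$ with all $d\lambda_i$ integral.
Let $\pi:Z\to\X_B$ be a log resolution of $D$, $\operatorname{div}x$, $\operatorname{div}s$ and the fractional ideal $(x^{-d\lambda_i}\sigma_i^d)_i$. Write the pullback of that ideal as $\mathcal O_Z(-dk'F)$.
Then $F$ is supported over $x=0$, and $\cN=\pi^*\cL_{q'}/k'-F$ is semiample and big over $B$.
Let $D'$ be the strict transform of $D$, write $K_Z+D'=\pi^*(K_{\X_B}+D)+\Gamma$, and put
\[
\Theta=\frac{l-1}l\,\pi^*\!\operatorname{div}s+\frac klF+\Big(1+\frac cl\Big)\pi^*\!\operatorname{div}x,\qquad \cM=\pi^*\cL_q+\lceil\Gamma-\Theta\rceil .
\]
Since $\cL_q=\frac k{k'}\cL_{q'}+lK_\X$, we have $\cM-D'\sim_\Q K_Z+\{\Theta-\Gamma\}+\frac kl\cN$.
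By vanishing, $H^0(Z,\cM)\to H^0(D',\cM|_{D'})$ is surjective.

The divisor $D'$ is not a component of $\Gamma-\Theta$, and $\Gamma|_{D'}=K_{D'/D}$.
So $\bar s$ defines a section of $\cM|_{D'}$ provided that
\[
\ord_E\bar s+A_D(E)-\ord_E(\Theta|_{D'})>0
\]
for every prime divisor $E\subset D'$.
If $\ord_Ex=0$, the left-hand side is $l^{-1}\ord_E\bar s+A_D(E)$, which is positive as $Y$ is klt.
Otherwise, with $u=\ord_E/\ord_Ex$, it is a positive multiple of $u(\bar s)+k\psi_{q'}(u)+lA(u)-c$. This is positive by the choice of $c$ and the discussion before \eqref{eq:adjointF}.

Let $\tilde s\in H^0(Z,\cM)$ extend $\bar s$.
Over $\{x\ne0\}=\X\times\mathbb G_m$, the positive part of $\lceil\Gamma-\Theta\rceil$ is exceptional. Hence $\tilde s=\sum_jx^js_j$ with $s_j\in\Lambda_q$, and $s_0$ lifts $\bar s$.
Since $(Z,\{\Theta-\Gamma\})$ is klt, every divisor $\tilde E$ over $\{y\neq0\}$ satisfies $\ord_{\tilde E}\tilde s+A_{\X_B}(\tilde E)>\ord_{\tilde E}\Theta$.
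This open set is also $\X\times\mathbb G_m$, with $x=t/y$. Taking $\tilde E=E\times\mathbb G_m$ for a vertical valuation $u=u_E$, we get
\[
u(s_0)\ge\min_j\{j+u(s_j)\}>\frac{l-1}lu(s)-\frac kl\varphi_{q'}(u)+\frac cl-A(u).
\]
Adding $k\varphi_{q'}(u)+lA(u)$ to both sides gives \eqref{eq:iterate}.
\end{proof}

\begin{corollary}\label{cor:initial}
If $\G$ is adjoint, so is $\ini\G$. If $\G$ is also $T$-invariant, then $\G_\xi$ is adjoint for all $\xi\in N_\Q$.
\end{corollary}

\begin{proof}
Let $\beta\in N$. If $\G$ is $\beta$-invariant, then $(\G_\beta)_K=\G_K\circ\beta(t)$, so $\G_\beta$ is adjoint. Rational twists follow by scaling.

For general $\G$, let $(s_i)$ be orthogonal for $\G$ and $\W_\beta$, and put $a_i=\W_\beta(s_i)$.
The $R$-basis $t^{-a_i}\beta(t)s_i$ is orthogonal for the adjoint norm $\G_K\circ\beta(t)^{-1}$, has values $\G(s_i)-a_i$, and reduces to $\ini_\beta s_i$.
So this norm reduces to $(\ini_\beta\G)_{-\beta}$. By Theorem~\ref{thm:extension} and the first paragraph, $\ini_\beta\G$ is adjoint. Apply this to $\beta_1,\dots,\beta_e$ in turn.
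\end{proof}

\subsection{Approximation by test configurations}

The next result takes the place of entropy approximation, proved for manifolds by Trusiani \cite{Tru26}. Perturbing a test configuration by its canonical class goes back to Li--Xu \cite{LX14}; compare the log discrepancy models of \cite{DZ25}.

\begin{proposition}\label{prop:approx}
Let $\G$ be an adjoint filtration with a slope. There are Fubini--Study functions $\theta_j$ for $H$ with $d_1(\F_{\theta_j},\G)\to0$ and $\limsup M(\theta_j)\le\D(\G)$. They are $T$-invariant if $\G$ is.
\end{proposition}

\begin{proof}
Twisting by scalars, assume $\G\ge k$ in degree $(k,m)$. Let $\eps>0$ be small and rational.
By (T4), choose $q'=(k',-k'\eps)$ so that the nef class $\cN=[H-\eps K_Y,\psi_{q'}]$ satisfies
\[
a:=\cN^{n+1}=(n+1)I(1,-\eps)+O(\eps^2).
\]
Let $Z\to Y\times\PP^1$ be a $\C^*$-equivariant log resolution on which $\cN$ is defined.
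Let $\Delta$ be the sum of the horizontal exceptional divisors, with coefficients slightly less than $1$.
Then $\cK=K_Z^{\log}+\Delta$ is the sum of $K_Y$, of $\sum_{E\subset Z_0}b_EA(v_E)E$, and of an effective horizontal exceptional divisor.

Over $\PP^1$, the class $\cN$ is semiample and $Z_0$ is trivial. So $\cK+\cN/\eps$ is, over $\PP^1$, big and $\Q$-linearly equivalent to the log canonical class of a klt pair.
By \cite[Theorem 1.2]{BCHM10}, $\cN+\eps\cK$ has an ample model $(\Y,\cH)$ over $\PP^1$, and $Z\dashrightarrow\Y$ is a birational contraction.
This is a normal ample test configuration for $(Y,H)$, say $\cH=[H,\theta]$.
By construction, $\F_\theta$ is the right-hand side of \eqref{eq:adjointF} for $q=(k,0)$ and $l=k\eps$.
Thus $0\le\F_\theta\le\G$ in divisible degrees, and $\theta$ is invariant if $\G$ is.

Put $h=\cH^{n+1}=\vol(\cN+\eps\cK)$.
The class $2\eps\cN+\eps\cK$ is pseudoeffective, since it is an effective divisor plus $\eps(2H+(1-2\eps)K_Y)$. Therefore
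\[
(1-2\eps)^{n+1}a\le h\le(n+1)I(1,0).
\]
It follows that $h-a=O(\eps)$ and $d_1(\F_\theta,\G)=E(\G)-E(\theta)=O(\eps)$.
As $\cK$ pushes forward to $K_\Y^{\log}$, the Khovanskii--Teissier inequality gives
\begin{align*}
\eps K_\Y^{\log}\cdot\cH^n=h-\cN\cdot\cH^n&\le h-a^{\frac1{n+1}}h^{\frac n{n+1}}=\frac{h-a}{n+1}+O(\eps^2)\\
&\le I(1,0)-I(1,-\eps)+O(\eps^2).
\end{align*}
Divide by $\eps$, let $\eps\to0$, and use (T3).
\end{proof}

\subsection{Two estimates}

Let $\alpha>0$ be the $\alpha$-invariant of $(Y,H)$ \cite[\S9]{BHJ17}, so that $v(s)\le kA(v)/\alpha$ for $0\neq s\in H^0(Y,kH)$.
For a Fubini--Study function $\psi$ of $H$ and $v\in Y^{\rm div}$, we have
\begin{equation}\label{eq:mass}
\psi(v)=-2c<0\quad\Longrightarrow\quad\mu_\psi(-\infty,-c]\ge\min\{1,\alpha c/A(v)\}^n,
\end{equation}
where the minimum is $1$ for trivial $v$.
Indeed, $\F_\psi(s)\le v(s)-2ck$, which settles the trivial case. Otherwise we must bound the codimension of $\{v>ck\}$ from below.
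On an Okounkov body whose flag starts with the divisor of $v$, the valuation becomes a linear function with minimum $0$ and maximum at most $A(v)/\alpha$ \cite{LM09}.
A homothety centered at a minimum point gives \eqref{eq:mass}; compare \cite{Fuj19}.

The first estimate converts asymptotic information into information in each degree.
Put $q_1=(1,m_0)$ and $q_2=(1,2m_0)$. Let $S^+$ and $\Lambda^+$ be the subrings with degrees in $\Z_{\ge0}q_1+\Z_{\ge0}q_2$.

\begin{proposition}\label{prop:rigid}
Let $\G$ be an adjoint filtration with a slope, and suppose $\|\G\|_1\le\eta$ and $\D(\G)\le\eta$. Then $|\G(s)|\le C\eta k$ for every nonzero $s\in S^+$ of degree $(k,m)$.
\end{proposition}

\begin{proof}
Write $\psi_j=\psi_{(j,0)}$, and let $j\to\infty$ by divisibility.
If $\psi_j(v)=-2c<-A(v)$, then \eqref{eq:mass} gives $\|\psi_j\|_1\ge c\min\{1,\alpha/2\}^n$. So $\psi_j+A\ge-C\|\psi_j\|_1$ everywhere.
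By \eqref{eq:adjointF} and (T4), $\G\ge-C\eta$ on $S_{q_1}$ and $S_{q_2}$. These generate $S^+$, which proves the lower bound.

For the upper bound, let $q=(k,m)\neq0$ be a degree of $S^+$, and put $P=H_q/k$ and $\theta=\psi_q$.
Then $\theta\ge-C\eta$, and we must show $\sup\theta\le C\eta$.
Multiplying sections and using (T1) and (T4), we get for rational $\eps>0$
\[
(n+1)\,I\big((1,0)+\eps q/k\big)\ge\big([H,\psi_j]+\eps[P,\theta]\big)^{n+1}.
\]
The coefficients on the right converge monotonically in $j$, and the constant term tends to $(n+1)I(1,0)$.
Since $I$ is homogeneous of degree $n+1$, differentiating the limit at $\eps=0$ gives
\begin{equation}\label{eq:tangent}
\lim_j\,[P,\theta]\cdot[H,\psi_j]^n\le(n+1)I(1,0)+\tfrac mk\dot I\le C\eta .
\end{equation}
Set $\theta'=\theta+C\eta\ge0$ and $\psi'=\psi_j-c_n\eta$, which is nonpositive by Lemma~\ref{lem:sup}. These shifts change the left side of \eqref{eq:tangent} by at most $C\eta$.
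As $2H-P$ is ample, $\theta'/2$ is a Fubini--Study function for $H$, and $[2H-P,0]\cdot[H,\psi']^n\le0$. By (T1) and (T2),
\begin{align*}
[P,\theta']\cdot[H,\psi']^n\ge2[H,\theta'/2]\cdot[H,\psi']^n&\ge2V\big(E(\theta'/2)+nE(\psi')\big)\\
&\ge\tfrac V{n+1}\sup\theta'+2nVE(\psi').
\end{align*}
Since $\lim_jE(\psi')\ge-C\eta$, we conclude that $\sup\theta\le C\eta$.
\end{proof}

The second estimate is a Sobolev inequality. Its exponent appears in Sz\'ekelyhidi's thesis \cite{Sze06}, and an Archimedean counterpart is due to Di~Nezza--Guedj--Lu \cite{DGL21}.

\begin{lemma}\label{lem:sobolev}
Let $(Y,H)$ be any klt polarized variety with $H\pm K_Y$ ample and with $\alpha$-invariant at least $\alpha$. Then every Fubini--Study function satisfies
\[
\|\psi\|_p\le2^p\alpha^{-1}M(\psi)+C(n,\alpha)\|\psi\|_1 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sup}, $|\sup\psi|\le c_n\|\psi\|_1$, so we may assume $\sup\psi=0$.
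Then $\mu_\psi(-\infty,-c]<1$ for $c>0$. If $\psi(v)=-2c<0$, then \eqref{eq:mass} and Chebyshev's inequality give $(\alpha c/A(v))^n\le(\|\psi\|_p/c)^p$.
Since $p/n=p-1$, this says
\begin{equation}\label{eq:pointwise}
|\psi|^p\le2^p\alpha^{-1}\|\psi\|_p^{p-1}A .
\end{equation}
For rational $c>0$, the filtration of $\max\{\psi,-c\}$ is at least $\F_\psi$ and at least $-ck$. With (T2), this gives
\[
\int(|\lambda|-c)_+\,d\mu_\psi\le E(\max\{\psi,-c\})-E(\psi)\le\int(|\psi|-c)_+\MA(\psi).
\]
Integrating against $p(p-1)c^{p-2}dc$ yields $\|\psi\|_p^p\le\int|\psi|^p\MA(\psi)$.
By \eqref{eq:pointwise}, $\|\psi\|_p\le2^p\alpha^{-1}\int A\MA(\psi)$.
Finally $|\bar S|\le n$, and $[H\pm K_Y,0]\cdot[H,\psi]^n\le0$ implies $|K_Y\cdot[H,\psi]^n|\le-[H,\psi]^{n+1}=(n+1)V\|\psi\|_1$. Now apply (T3).
\end{proof}

\subsection{The stability result}\label{sec:stab}

\begin{theorem}\label{thm:stability}
Assume that $(Y,H)$ is uniformly relatively K-stable. Put $\G=\ini\F$ and $\eta=\CM_\chi(\X',\X)$.
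Then $\eta\ge0$, and $\X'_0$ is reduced if $\eta=0$. Moreover, there is $\xi\in N_\Q$ such that
\begin{equation}\label{eq:close}
\|\G_{-\xi}\|_1\le C\eta,\qquad|\G_{-\xi}(s)|\le C\eta k\quad\text{for }0\ne s\in S^+_{(k,m)} .
\end{equation}
\end{theorem}

\begin{proof}
The filtration $\G$ is adjoint by Theorem~\ref{thm:extension} and Corollary~\ref{cor:initial}.
By \eqref{eq:initial}, Propositions~\ref{prop:slope} and~\ref{prop:approx}, and stability, there is $\xi\in N_\R$ with
\[
\eta\ge\D(\G)+\langle\G,\chi\rangle\ge\delta_0\|\G_{-\xi}\|_1 .
\]
The first inequality is strict unless $\X'_0$ is reduced.
For any $\xi'\in N_\Q$, \eqref{eq:Dtwist} gives
\[
\D(\G_{-\xi'})=\D(\G)+\langle\G,\chi\rangle-\langle\G_{-\xi'},\chi\rangle\le\eta+C\|\G_{-\xi'}\|_1 .
\]
So Proposition~\ref{prop:rigid} gives \eqref{eq:close} for $\xi'$, with $\eta+|\xi'-\xi|$ in place of $\eta$.
If $\eta>0$, replace $\xi$ by a nearby $\xi'$.
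If $\eta=0$, letting $\xi'\to\xi$ shows that $\G=\W_\xi$ on $S^+$. Then $\xi$ is rational, because $\G$ has rational values and $T$ acts faithfully on $S^+$.
\end{proof}

\section{Main results}\label{sec:main}

We keep the notation of Theorem~\ref{thm:stability}.

\subsection{Constructing the twist}

We use Hoffman's bound \cite{Hof52} in the following form.
Fix a finite set $\Omega$ of rational linear forms on $N_\R$. Consider any solvable finite system of inequalities $\omega(\zeta)\ge c$, with $\omega\in\Omega$ and $c\in\Q$.
If $\xi\in N_\Q$ satisfies the system up to an error $\eta$, then there is a rational solution $\zeta$ with $|\zeta-\xi|\le C_\Omega\eta$.
The constant $C_\Omega$ depends only on $\Omega$. This is why $\delta$ will not depend on the family.

\begin{proposition}\label{prop:twist}
There are $\zeta\in N_\Q$ with $|\zeta-\xi|\le C\eta$, an element $g\in\Aut(Y,H)$, and a twist $\X''$ of $\X$ by $g\zeta g^{-1}$, such that $d_1(\X',\X'')\le C\eta$.
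Moreover, $K_{\X''}$ is $\Q$-Cartier, and the special fiber $(Y'',H'')$ is klt, has $H''\pm K_{Y''}$ ample, and has $\alpha$-invariant at least $\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1: the equations of $\X$.}
Let $P=\operatorname{Sym}(S_{q_1}\oplus S_{q_2})$, and let $J$ be the kernel of the surjection $\rho_0:P\to S^+$.
Fix a graded $T$-invariant complement $Q$ of $J$. Fix also finitely many homogeneous weight vectors $f_j$, of weights $\omega_j$, generating $J$.
These data depend only on $(Y,H)$.

Choose bases $(\bar e_i)$ of $S_{q_1}$ and $S_{q_2}$ compatible with $\F$ and with the flag of ordered weights. Put $z_i=\ini\bar e_i$, so that $P=\C[z_i]$.
Choose lifts $e_i\in\Lambda^+$ with $\nu'(e_i)=\F(\bar e_i)=\G(z_i)$, and define $\rho:P_R\to\Lambda^+$ by $z_i\mapsto e_i$.
Its reduction is $\bar\rho=\rho_0\circ\gamma$, where $\gamma(z_i)=\bar e_i$.
Here $\gamma$ lies in the unipotent group $U$ of graded automorphisms of $P$ that differ from the identity by a map strictly raising weights.

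It follows that $\rho:Q_R\to\Lambda^+$ is an isomorphism.
So each $f\in P_K$ has a normal form $\nf(f)\in Q_K$ with the same image under $\rho$.
Modulo $t$, the element $\nf(f_j)\in Q_R$ involves only weights larger than $\omega_j$.

For $\zeta\in N_\Q$, let $\wt_\zeta$ be the scalar extension to $P_K$ of the weight filtration of $\zeta$. Let $\nu_\zeta$ be the norm on the vector space $\Lambda_K^+$ obtained by transporting $\wt_\zeta|_{Q_K}$ through $\rho$.
Consider the conditions
\begin{equation}\label{eq:system}
\wt_\zeta(\nf f_j)\ge\omega_j(\zeta)\qquad\text{for all }j .
\end{equation}
They form a system of linear inequalities in $\zeta$, solved by $\zeta=0$.
The linear parts are differences of weights of $P$ in the degrees of the $f_j$. So they lie in a finite set depending only on $(Y,H)$.

By \eqref{eq:close} and submultiplicativity of $\nu'$, in degree $q=(k,m)$ we have
\begin{equation}\label{eq:compare}
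\begin{gathered}
\nu'(\rho f)\ge\wt_\xi(f)-C\eta k,\\
\vol(\nu',\nu_\xi)=w_{\G_{-\xi}}(q)\le C\eta k\dim S_q .
\end{gathered}
\end{equation}
In the finitely many degrees of the $f_j$, \eqref{eq:det} now gives $\nu'\le\nu_\xi+C\eta$. Hence
\[
\wt_\xi(\nf f_j)=\nu_\xi(\rho f_j)\ge\nu'(\rho f_j)-C\eta\ge\omega_j(\xi)-C\eta .
\]
By Hoffman's bound, \eqref{eq:system} has a rational solution $\zeta$ with $|\zeta-\xi|\le C\eta$.
Both \eqref{eq:close} and \eqref{eq:compare} then hold for $\zeta$ as well.

\smallskip
\emph{Step 2: $\nu_\zeta$ is submultiplicative.}
Choose a basis of $J$ consisting of products $z^af_j$ with $z^a$ a monomial.
Define an $R$-linear map $\Phi$ on $P_R$ by $\Phi|_Q=0$ and $\Phi(z^af_j)=z^a\nf(f_j)$. Let $\operatorname{pr}$ be the projection to $Q$ along $J$.
Then $\rho=\rho\operatorname{pr}+\rho\,\Phi$.
Modulo $t$ the map $\Phi$ strictly raises weights, so $\Phi^i\to0$ $t$-adically in each degree. Thus $\nf=\sum_{i\ge0}\operatorname{pr}\Phi^i$.

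Neither $\operatorname{pr}$ nor, by \eqref{eq:system}, $\Phi$ decreases $\wt_\zeta$. So $\nf$ does not decrease it either.
Therefore $\nu_\zeta$ is the quotient norm of $\wt_\zeta$ under $\rho$, and is submultiplicative.
Likewise, its reduction is the quotient filtration of $\wt_\zeta$ under $\bar\rho$.

\smallskip
\emph{Step 3: the reduction of $\nu_\zeta$ is a weight filtration.}
Work in the degrees of the $f_j$. Let $\mathbb V$ be the affine space of graphs of graded linear maps $J\to Q$ that strictly raise weights.
Its points are exactly the graded subspaces whose initial terms span $J$, so $U$ and $T$ act on it.
The point $\gamma^{-1}J=\ker\bar\rho$ is the graph of $-\nf$ modulo $t$.
By Step 2 this map does not decrease $\zeta$-weights. Hence $\zeta(\tau)\gamma^{-1}J$ has a limit in $\mathbb V$ as $\tau\to0$, after clearing denominators in $\zeta$.
Orbits of unipotent groups on affine varieties are closed \cite{Ros61}, so the limit lies in the orbit $UJ$.

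Let $U_J$ be the stabilizer of $J$.
A proper $T$-stable subalgebra of the nilpotent algebra $\operatorname{Lie}U$ has a strictly larger, $T$-stable normalizer.
We can therefore find weight vectors $X_1,\dots,X_b$ forming a basis of a complement to $\operatorname{Lie}U_J$, such that each $\operatorname{span}(X_i,\dots,X_b)+\operatorname{Lie}U_J$ is a subalgebra.
Then $(c_i)\mapsto\exp(c_1X_1)\cdots\exp(c_bX_b)J$ is a $T$-equivariant isomorphism $\A^b\to UJ$.

Since the limit exists, only $X_i$ of nonnegative $\zeta$-weight occur in the coordinates of $\gamma^{-1}J$.
So $\gamma^{-1}=\gamma_+g^{-1}$, where $\gamma_+$ preserves $\wt_\zeta$ and $g\in U_J$.
The element $g$ acts on $S^+$, hence on $Y$ and on $H=2H_{q_1}-H_{q_2}$.
As $\bar\rho=g\rho_0\gamma_+^{-1}$, the reduction of $\nu_\zeta$ is the weight filtration of $g\zeta g^{-1}$ on $S^+$.

\smallskip
\emph{Step 4: the model.}
After adjoining a root of $t$ and rescaling, we may assume in this step that $\zeta$ is integral. The Rees algebra
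\[
\mathcal A=\bigoplus_{j\in\Z}\{s\in\Lambda^+:\nu_\zeta(s)\ge j\}\,x^{-j}
\]
is an algebra over $\mathcal O(B)=R[x,y]/(xy-t)$, with $y=t/x$.
It is free, with basis $x^{-\wt_\zeta(f)}\rho(f)$ for $f$ in a weight basis of $Q$, and it is generated in degrees $q_1$ and $q_2$.
It therefore defines a flat family $\mathfrak X\to B$ in a product of two projective spaces, with tautological bundles $\mathfrak L_{q_1}$ and $\mathfrak L_{q_2}$. Define $\mathfrak L_q$ for all $q$ by linearity.

Over $x\ne0$ this family is $\X\times\mathbb G_m$.
Over $y=0$ it is, by Step 3, the product test configuration of $g\zeta g^{-1}$. In particular, the fiber over the origin is $Y$.
The only $\C^*$-invariant open neighborhood of the origin is $B$ itself.
So all fibers are normal and integral, and each $\mathfrak L_q$ with $q\neq0$ is relatively ample, with direct image locally free and compatible with base change.
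For the same reason, $H^0(\mathfrak X,\mathfrak L_q)=\mathcal A_q$ in the degrees of $S^+$.

Over $y\ne0$, the pair $(\mathfrak X,\mathfrak L_{(1,0)})$ is the product of $\mathbb G_m$ with a model $(\X'',\cL'')$, whose special fiber $Y''$ is normal.
The order of vanishing along $Y''$, computed in the bundles $\mathfrak L_q$, is a multiplicative norm $\nu''$ on $\Lambda_K$ extending $\nu_\zeta$.
Sections extend across the fiber over the origin, which has codimension two. Thus $H^0(\mathfrak X,\mathfrak L_q)$ is the Rees module of $\nu''$ on $\Lambda_q$ for every $q$.
Restricting to $y=0$ shows that $\X''$ is a twist of $\X$ by $g\zeta g^{-1}$.

The classes $m_0K_{\mathfrak X}$ and $\mathfrak L_{q_2}-\mathfrak L_{q_1}$ are $\Q$-linearly equivalent outside the irreducible principal divisor $\{x=0\}$, hence everywhere.
So $K_{\X''}$ is $\Q$-Cartier and $H''\pm K_{Y''}$ is ample. The family over $x=0$ is a $\Q$-Gorenstein test configuration for $Y''$ with central fiber $Y$.
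By inversion of adjunction, $Y''$ is klt, and log canonical thresholds of divisors in $|kH''|$ do not increase under specialization to $Y$. This gives the bound on the $\alpha$-invariant.

\smallskip
\emph{Step 5: the distance.}
Let $s\neq0$ have degree $(k,0)$, and write $\nu'(s)-\nu''(s)=ck$. Note that $(k,0)+kq_2=2kq_1$.
By \eqref{eq:compare} for $\zeta$, the relative spectrum of $\nu'$ and $\nu''$ in degree $2kq_1$ is bounded below by $-C\eta k$ and has mean at most $C\eta k$.
On the subspace $s\Lambda_{kq_2,K}$ we have $\nu'\ge\nu''+(c-C\eta)k$, because $\nu''$ is multiplicative.
This subspace has proportion at least $1/C$, so $c\le C\eta$.

Thus the limit measure of $\nu'$ relative to $\nu''$, in the degrees $(k,0)$, is supported in $(-\infty,C\eta]$.
Its mean is $E(\F)-E(\W_\zeta)=E(\G_{-\zeta})\ge-C\eta$. Hence $d_1(\X',\X'')\le C\eta$.
\end{proof}

\subsection{Proof of the main results}

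\begin{proof}[Proof of Theorem~\ref{thm:klt}(i) and Theorem~\ref{thm:main}]
Let $\X''$ be the twist from Proposition~\ref{prop:twist}. By \eqref{eq:twistCM} and \eqref{eq:initial},
\[
\CM(\X')-\CM(\X'')=\eta-\langle\G,\chi\rangle-\Fut(\zeta)=\eta-\langle\G_{-\zeta},\chi\rangle\le C\eta .
\]
This bound persists under normalized base change of $\X'$.
Let $\F''$ be the filtration of $\X'$ relative to $\X''$, so that $\|\F''\|_1\le C\eta$.
Apply Proposition~\ref{prop:slope}, Theorem~\ref{thm:extension} and Proposition~\ref{prop:approx} with $\X''$ in place of $\X$; these statements need no stability and are unaffected by rescaling the polarization.
We obtain Fubini--Study functions $\theta_j$ on $(Y'',H'')$ converging to $\F''$ in $d_1$, with $\limsup M(\theta_j)\le C\eta$.
Convergence in $d_1$ implies $\mu_{\theta_j}\to\mu_{\F''}$ weakly. By Lemma~\ref{lem:sobolev},
\[
d_p(\X',\X'')=\|\F''\|_p\le\liminf_j\|\theta_j\|_p\le C\eta .
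\]
This is \eqref{eq:main}.

If $\eta=0$, then $\X'$ and $\X''$ have the same norm by Lemma~\ref{lem:sup}, and $\X'_0$ is reduced by Theorem~\ref{thm:stability}. So $\X'$ is a twist.

For the converse, we first show that every $g\in\Aut(Y,H)$ preserves $\W_\chi$.
Apply $\CM_\chi\ge0$ to the trivial model and the product test configuration of a multiple of $g\chi g^{-1}$.
This gives $\langle\W_{g\chi g^{-1}},\chi\rangle\ge-\Fut(\chi)=|\chi|^2$, that is, $d_2(\W_{g\chi g^{-1}},\W_\chi)=0$. The two filtrations agree by Lemma~\ref{lem:sup}.
Now let $\X'$ be a twist by $\beta$, and write $\beta=g\zeta g^{-1}$ with $\zeta\in N_\Q$. Then
\[
\CM_\chi(\X',\X)=\Fut(\beta)+\langle\W_\beta,\chi\rangle=\Fut(\zeta)+\langle\W_\zeta,\chi\rangle=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klt}(ii)]
Let $\psi$ be $T$-invariant. After base change, its test configuration has reduced central fiber. The associated model then has relative CM degree $\eta=M(\psi)+\langle\F_\psi,\chi\rangle$.
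As reduction does not increase $d_1$, \eqref{eq:main} gives $\beta=g\zeta g^{-1}$, with $\zeta\in N_\Q$, such that $d_1(\F_\psi,\W_\beta)\le\eta/\delta$.
By invariance of $\psi$, we have $d_1(\W_\beta,\tau\W_\beta)\le2\eta/\delta$ for all $\tau\in T$.

Lemma~\ref{lem:sup} now shows that $\omega(\zeta)\ge\omega'(\zeta)-2c_n\eta/\delta$ whenever some $g^{-1}\tau g$, acting on $H^0(Y,H)$, has a nonzero component from weight $\omega'$ to weight $\omega$.
By Hoffman's bound there is a rational $\zeta'$, with $|\zeta'-\zeta|\le C\eta/\delta$, satisfying $\omega(\zeta')\ge\omega'(\zeta')$ for all these pairs.
The filtration $\W_{g\zeta'g^{-1}}$ is generated in degree one, so it is $T$-invariant.

Its stabilizer in $\Aut(Y,H)$ contains $g\zeta'g^{-1}$ and has $T$ as a maximal torus. Conjugating inside this stabilizer, we find $\xi\in N_\Q$ with $\W_\xi=\W_{g\zeta'g^{-1}}$.
Then $d_1(\F_\psi,\W_\xi)\le C\eta/\delta$, as required.
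\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klt}(iii)]
We adapt \cite[Proposition 8.5]{BHJ17}. Let $\X'$ be the blowup of $\X$ at a smooth point of $Y$, polarized by $\cL-\eps E$ for small rational $\eps>0$.
By \eqref{eq:WO}, $\CM(\X')-\CM(\X)=O(\eps^n)$.
In large divisible degree $k$, the quotient of the two lattices is $\bigoplus R/t^{\eps k-|a|}$, the sum over $a\in\Z_{\ge0}^n$ with $|a|<\eps k$.
So $d_r(\X,\X')$ is a positive constant times $\eps^{1+n/r}$ for every $r\ge1$.
In particular $\langle\F,\chi\rangle=O(\eps^{n+1})$, and $\CM_\chi(\X',\X)=O(\eps^n)$.

All norms on $N_\R$ are equivalent, so every twist satisfies $d_r(\X,\X'')\le C_rd_1(\X,\X'')$. The triangle inequality gives
\[
d_r(\X,\X')\le C_rd_1(\X,\X')+(C_r+1)\,d_r(\X',\X'').
\]
Thus for $r>p$ and small $\eps$, every twist is at $d_r$-distance at least a fixed multiple of $\eps^{1+n/r}$ from $\X'$. Since $1+n/r<n$, the estimate fails as $\eps\to0$.
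\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:csck}]
The Futaki invariant vanishes, so $\chi=0$. Theorem~\ref{thm:main} gives the inequality and the equivalence of (i) and (ii).

Assume (ii), and let $\Lambda,\Lambda'$ now denote the section rings of $\X,\X'$ in divisible degrees.
The filtrations that the two models induce on each other's special fibers have the same associated graded ring \cite{BX19}, namely
\[
\bigoplus_{j\in\Z}\frac{\Lambda\cap t^j\Lambda'}{(t\Lambda\cap t^j\Lambda')+(\Lambda\cap t^{j+1}\Lambda')} .
\]
For a twist this is the section ring of $Y$. So the filtration on $\X'_0$ is finitely generated and gives (iii).

Assume (iii). Then $\X'_0$ is smooth, and so is $\X'$ over $R$. Deforming the cscK metric of $Y$ shows that the Calabi functional of $(\X'_0,\cL'_0)$ has infimum zero. Donaldson's lower bound \cite{Don05} gives K-semistability, hence (iv).

Assume (iv). Apply Proposition~\ref{prop:slope}, Theorem~\ref{thm:extension} and Proposition~\ref{prop:approx} with the models exchanged. This gives $\CM(\X)-\CM(\X')\ge\limsup M(\theta_j)\ge0$, hence (i).
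\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Choose signs so that $\X_\xi$ has filtration $\W_\xi$. The element $\xi$ of \cite{Fre25} is the orthogonal projection of $\F$ to $N_\R$.
Hence $\Fut(\xi)=-\langle\F,\chi\rangle$, and $\CM_\chi(\X',\X)=\CM(\X')-\CM(\X_\xi)$.
Take $\cZ$ equivariant. Then the $e_i$ in Proposition~\ref{prop:twist} can be chosen to be weight vectors. With this choice $\nu_\zeta$ is the norm of $\X_\zeta$, so $\X''=\X_\zeta$.
\end{proof}

\end{document}
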